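\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathtools}
\usepackage{enumitem}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Prim}{Prim}
\newcommand*{\C}{\mathbb C}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\R}{\mathbb R}
\newcommand*{\N}{\mathbb N}
\newcommand*{\T}{\mathbb T}
\newcommand*{\Comp}{\mathbb K}
\newcommand*{\Otwo}{\mathcal O_2}
\newcommand*{\Cst}{\textup C^*}
\newcommand*{\Cont}{\textup C}
\newcommand*{\Id}{\textup{Id}}
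\newcommand*{\ev}{\textup{ev}}
\newcommand*{\KK}{\textup{KK}}
\newcommand*{\K}{\textup K}
\newcommand*{\ideal}{\mathfrak p}
\newcommand*{\defeq}{\mathrel{\vcentcolon=}}
\newcommand*{\norm}[1]{\lVert#1\rVert}
\newcommand*{\step}[1]{\overset{#1}{\rightsquigarrow}}
\newcommand*{\cstar}{\texorpdfstring{\(\mathrm C^*\)-\hspace{0pt}}{C*-}}

\begin{document}
\title[Nuclear \cstar{}algebras are iterated crossed products]
{Separable nuclear \cstar{}algebras\\are iterated crossed products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that a non-zero separable \cstar{}algebra is nuclear if and
  only if its stabilisation can be obtained from the compact operators
  by ten successive crossed products, five by the integers and five by
  the circle.  The same sequence of groups leads from any non-zero
  separable nuclear \cstar{}algebra to any other.  We assume neither
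  simplicity nor the Universal Coefficient Theorem.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:introduction}

Which \cstar{}algebras can be built from the complex numbers by taking
crossed products?  If the groups are amenable, then the result is
nuclear.  We show that, for separable \cstar{}algebras up to stable
isomorphism, this is the only restriction.  Let~\(\Comp\) denote the
compact operators and~\(\T\) the circle group.  If~\(A\) is a non-zero
separable nuclear \cstar{}algebra, then
\begin{equation}
  \label{eq:intro}
  A\otimes\Comp \cong
  \Comp\rtimes\Z\rtimes\Z\rtimes\Z\rtimes\T\rtimes\T
  \rtimes\Z\rtimes\Z\rtimes\T\rtimes\T\rtimes\T
\end{equation}
for suitable actions (Theorem~\ref{the:main}).  Here each group acts
on the crossed product to its left.  Only the actions depend on~\(A\).
No ideals, quotients, extensions or inductive limits are taken between
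the steps.

Our starting point is the work of Buss and Meyer~\cite{BM} on groupoid
fibrations.  They show that a fibration \(L\to H\) with fibre~\(G\)
makes~\(H\) act on~\(\Cst(G)\), in the sense of Fell bundles, with
crossed product~\(\Cst(L)\).  So an iterated crossed product is again
a groupoid \cstar{}algebra as long as each action comes from a
fibration.  Buss and Sims~\cite{BS} later found that some nuclear
\cstar{}algebras are not even stably isomorphic to groupoid
\cstar{}algebras.  By~\eqref{eq:intro}, iterated crossed products
reach all of these once we allow arbitrary actions.

The model for such a result is the theory of injective factors.  By
the work of Connes and Haagerup \cite{Connes, Haagerup}, an injective
factor with separable predual is, up to stabilisation, a crossed
product of a commutative von Neumann algebra by~\(\Z\).  For
\cstar{}algebras, similar descriptions are known for special classes.
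A stable Kirchberg algebra that satisfies the Universal Coefficient
Theorem (UCT) is a crossed product of an \(\mathrm A\T\)-algebra
by~\(\Z\), see~\cite{Rordam:Book}.  Kirchberg and R\o rdam~\cite{KR}
write any stable, separable, nuclear \cstar{}algebra that absorbs the
Cuntz algebra~\(\Otwo\) as a crossed product of an approximately
homogeneous algebra by~\(\Z\).

For general nuclear \cstar{}algebras, the closest earlier results that
we know concern \(\KK\)-theory.  The bootstrap class of Rosenberg and
Schochet~\cite{RS} is closed under crossed products by \(\Z\)
and~\(\R\), among other operations, and its members satisfy the UCT.
Whether all separable nuclear \cstar{}algebras do so is a well known
open problem~\cite{STW}.  Kirchberg reduced it to crossed products
by~\(\T\) (see \cite[Exercise~23.15.12]{Blackadar:K}), and Barlak and
Szab\'o~\cite{BarlakSzabo} reduced it to crossed products of~\(\Otwo\)
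by finite cyclic groups.  These arguments replace an algebra by a
\(\KK\)-equivalent Kirchberg algebra, which forgets its ideals and
traces.  In~\eqref{eq:intro}, we recover the algebra itself.

The proof rests on three ideas.  First, Takai duality lets us undo a
crossed product by~\(\Z\) with one by~\(\T\).  Hence ``being an
iterated crossed product of'' is an equivalence relation~\(\approx\),
and it is compatible with tensor products.  Secondly,
\(\C\approx\Otwo\).  So Kirchberg's absorption theorem gives
\(S\approx S\otimes\Otwo\approx\C\) for simple~\(S\).  We take this
use of~\(\Otwo\) from the reductions of the UCT problem just
mentioned.  The third idea is an Eilenberg swindle: if
\(A\otimes B\cong B\) and \(B\approx\C\), then
\[
  A\approx A\otimes B\cong B\approx\C.
\]
Most of our work goes into constructing~\(B\).  It is an infinite
tensor power of \(A\otimes\Otwo\), defined in a way that needs no unit
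or projection.  For arbitrary~\(A\), the tensor shift leads to a prime
crossed product.  For prime~\(A\), a variant of the construction leads
to a simple one.  Two swindles thus take us from general algebras to
prime ones and from there to simple ones.

We do not decide the UCT problem, and we do not claim that ten steps
are optimal.  The actions in~\eqref{eq:intro} are not explicit because
they involve isomorphisms provided by classification theorems.

Section~\ref{sec:iterated} collects the general facts about crossed
products that we need.  Section~\ref{sec:Cuntz} leads from~\(\C\)
to~\(\Otwo\).  Section~\ref{sec:tensor} constructs the infinite tensor
powers, and Section~\ref{sec:ideals} studies how the shift moves their
ideals.  The main theorem is proved in Section~\ref{sec:main}.
Section~\ref{sec:applications} treats simple and prime algebras, draws
some consequences, and returns to groupoid fibrations.

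\section{Iterated crossed products}
\label{sec:iterated}

All \cstar{}algebras are separable, and simple or prime ones are
non-zero.  Ideals are closed and two-sided.  Tensor products are
minimal.  We write \(A\sim B\) if
\(A\otimes\Comp\cong B\otimes\Comp\).  For standard facts about
\cstar{}algebras, we refer to~\cite{Blackadar:OA}.

\begin{definition}
  \label{def:step}
  Let~\(G\) be a second countable, locally compact, Abelian group.  We
  write \(A\step{G}B\) if there is a continuous action~\(\alpha\)
  of~\(G\) on \(A\otimes\Comp\) with
  \((A\otimes\Comp)\rtimes_\alpha G\sim B\).
\end{definition}

This depends only on the stable isomorphism classes of \(A\)
and~\(B\).  For an action of~\(G\) on~\(A\) itself, we have
\(A\step{G}A\rtimes G\).

\begin{lemma}
  \label{lem:steps}
  Let \(A\step{G}B\).
  \begin{enumerate}
  \item\label{it:stable} The action may be chosen so that
    \((A\otimes\Comp)\rtimes_\alpha G\cong B\otimes\Comp\).
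  \item\label{it:dual} \(B\step{\hat G}A\).
  \item\label{it:tensor} If \(A'\step{G'}B'\), then
    \(A\otimes A'\step{G\times G'}B\otimes B'\).  In particular,
    \(D\otimes A\step{G}D\otimes B\) for any~\(D\).
  \item\label{it:nuclear} If~\(A\) is non-zero and nuclear, then so
    is~\(B\).
  \end{enumerate}
\end{lemma}

\begin{proof}
  For~\ref{it:stable}, replace~\(\alpha\) by
  \(\alpha\otimes\Id_\Comp\) and use
  \(\Comp\otimes\Comp\cong\Comp\).  The dual action is then an action
  of~\(\hat G\) on \(B\otimes\Comp\).  Its crossed product is stably
  isomorphic to~\(A\) by Takai duality~\cite{Takai}.  This
  gives~\ref{it:dual}.  Since our groups are amenable, the crossed
  products are reduced ones, and these commute with minimal tensor
  products.  This gives~\ref{it:tensor}.  Finally, crossed products by
  amenable groups and stable isomorphisms preserve nuclearity.
\end{proof}

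We shall use the following description of ideals in tensor products.

\begin{theorem}[{\cite[Theorem~B.45]{RW}}]
  \label{the:Prim}
  Let \(A_1,\dotsc,A_n\) be separable nuclear \cstar{}algebras.  The
  map \((\ker\pi_1,\dotsc,\ker\pi_n)\mapsto
  \ker(\pi_1\otimes\dotsb\otimes\pi_n)\) for irreducible
  representations~\(\pi_i\) is a homeomorphism from
  \(\prod\Prim A_i\) onto \(\Prim(A_1\otimes\dotsb\otimes A_n)\).
\end{theorem}

In particular, any non-zero ideal in
\(A_1\otimes\dotsb\otimes A_n\) contains
\(J_1\otimes\dotsb\otimes J_n\) for some non-zero ideals
\(J_i\subseteq A_i\).  And if~\(A_2\) is simple, then all ideals in
\(A_1\otimes A_2\) have the form \(J\otimes A_2\).

\begin{definition}
  \label{def:mixing}
  Let~\(\sigma\) be an automorphism of a non-zero
  \cstar{}algebra~\(B\).  We call~\(\sigma\) \emph{mixing} if for any
  non-zero ideals \(I,J\subseteq B\) there is~\(m_0\) with
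  \(I\cap\sigma^m(J)\neq0\) for all \(m\ge m_0\).  We call~\(\sigma\)
  \emph{spreading} if for any non-zero ideal~\(J\) and any primitive
  ideal~\(\ideal\) there is~\(m_0\) with
  \(\sigma^m(J)\not\subseteq\ideal\) for all \(m\ge m_0\).
\end{definition}

By Theorem~\ref{the:Prim}, the tensor product of two mixing
automorphisms of nuclear \cstar{}algebras is mixing.  The next lemma
turns these properties into statements about crossed products.  The
extra factor~\(\Cont(\T)\) saves us from checking that the powers
of~\(\sigma\) are properly outer.

\begin{lemma}
  \label{lem:rotation}
  Let~\(\sigma\) be an automorphism of a non-zero nuclear
  \cstar{}algebra~\(B\).  Let \(\lambda\in\T\) have infinite order,
  define \(\varrho(f)(\zeta)\defeq f(\lambda^{-1}\zeta)\) for
  \(f\in\Cont(\T)\), and let
  \[
    C\defeq (B\otimes\Cont(\T))\rtimes_{\sigma\otimes\varrho}\Z.
  \]
  If~\(\sigma\) is mixing, then~\(C\) is prime.  If~\(\sigma\) is
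  spreading, then~\(C\) is simple.
\end{lemma}

\begin{proof}
  Let \(z\in\Cont(\T)\) be the identity function, viewed as a unitary
  multiplier of~\(C\).  It commutes with \(B\otimes\Cont(\T)\).  The
  canonical unitary multiplier~\(U\) of~\(C\) satisfies
  \(UzU^*=\lambda^{-1}z\), that is, \(zUz^*=\lambda U\).  So
  conjugation by~\(z\) is the dual automorphism at~\(\lambda\).  The
  powers of~\(\lambda\) are dense in~\(\T\).  Hence any ideal in~\(C\)
  is invariant under the whole dual action, and thus under the
  faithful conditional expectation onto \(B\otimes\Cont(\T)\).  So a
  non-zero ideal in~\(C\) meets \(B\otimes\Cont(\T)\) in a non-zero
  ideal, which is invariant under \(\sigma\otimes\varrho\).  By
  Theorem~\ref{the:Prim}, there are a non-zero ideal \(J\subseteq B\)
  and a non-empty open set \(V\subseteq\T\) such that our ideal
  contains
  \begin{equation}
    \label{eq:translates}
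    \sigma^m(J)\otimes\Cont_0(\lambda^mV)
    \qquad\text{for all }m\in\Z.
  \end{equation}

  Let~\(\sigma\) be mixing.  A second non-zero ideal in~\(C\) contains
  \(I\otimes\Cont_0(W)\) for some \(I\neq0\) and
  \(W\neq\emptyset\).  There are arbitrarily large~\(m\) with
  \(W\cap\lambda^mV\neq\emptyset\).  So we may also arrange
  \(I\cap\sigma^m(J)\neq0\).  Then the two ideals have non-zero
  intersection.  Thus~\(C\) is prime.

  Let~\(\sigma\) be spreading.  A primitive ideal in
  \(B\otimes\Cont(\T)\) is the kernel of \(\pi\otimes\ev_\zeta\) for
  an irreducible representation~\(\pi\) of~\(B\) and \(\zeta\in\T\).
  There is~\(m\) with \(\zeta\in\lambda^mV\) and
  \(\pi(\sigma^m(J))\neq0\).  So no primitive ideal contains all the
  ideals in~\eqref{eq:translates}.  Hence they generate
  \(B\otimes\Cont(\T)\), and our ideal is all of~\(C\).
\end{proof}

\section{From the complex numbers to the Cuntz algebra}
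\label{sec:Cuntz}

This section contains everything that we need from classification
theory.  The first ingredient is Kirchberg's absorption theorem.

\begin{theorem}[{\cite[Theorem~3.8]{KP}}]
  \label{the:absorption}
  If~\(S\) is a unital, simple, separable, nuclear \cstar{}algebra,
  then \(S\otimes\Otwo\cong\Otwo\).  In particular,
  \(\Otwo\otimes\Otwo\cong\Otwo\).
\end{theorem}

\begin{corollary}
  \label{cor:absorption}
  If~\(S\) is simple, separable and nuclear, then
  \(S\otimes\Otwo\sim\Otwo\).
\end{corollary}

\begin{proof}
  The algebra \(S\otimes\Otwo\) is simple and purely infinite.  This
  is clear if \(S\sim\C\), and follows from
  \cite[Theorem~4.1.10]{Rordam:Book} otherwise.  So it contains a full
  projection~\(e\), and
  \(S\otimes\Otwo\cong S\otimes\Otwo\otimes\Otwo\sim
  e(S\otimes\Otwo)e\otimes\Otwo\cong\Otwo\).
\end{proof}

We also use the following four results.
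\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{it:rotation} For irrational~\(\theta\), the rotation
  algebra~\(A_\theta\) is a unital simple \(\mathrm A\T\)-algebra of
  real rank zero~\cite{EE}.  Its trace identifies \(\K_0(A_\theta)\)
  with \(\Z+\theta\Z\subseteq\R\) as an ordered group, and
  \(\K_1(A_\theta)\cong\Z^2\), see~\cite{PV}.
\item\label{it:Elliott} Let \(A\) and~\(B\) be unital simple
  \(\mathrm A\T\)-algebras of real rank zero.  Any order isomorphism
  \(\K_0(A)\to\K_0(B)\) that preserves the class of the unit and any
  isomorphism \(\K_1(A)\to\K_1(B)\) are induced by a common
  isomorphism \(A\to B\).  This is Elliott's theorem~\cite{Elliott}.
  Non-zero corners in such algebras are again of this type, see
  \cite[\S3.2]{Rordam:Book}.
\item\label{it:corner} Let~\(A\) be as in~\ref{it:Elliott} and let
  \(\rho\colon A\to eAe\) be an isomorphism for a projection
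  \(e\neq1\).  Then the crossed product \(A\rtimes_\rho\N\) is simple
  and purely infinite.  This is a special case of
  \cite[Theorem~3.1]{Rordam:Infinite}.
\item\label{it:KP} A separable, simple, nuclear, purely infinite
  \cstar{}algebra that satisfies the UCT and has vanishing
  \(\K\)-theory is stably isomorphic to~\(\Otwo\).  This is a special
  case of the Kirchberg--Phillips theorem, see \cite{Phillips,
    Rordam:Book}.
\end{enumerate}

From now on, let \(\theta\defeq(\sqrt5-1)/2\), so that
\(\theta^2=1-\theta\).

\begin{proposition}
  \label{pro:O2}
  We have
  \(\C\step{\Z}\Cont(\T)\step{\Z}A_\theta\step{\Z}\Otwo\).
\end{proposition}

\begin{proof}
  The trivial action and the rotation action give the first two steps.

  The group \(\Z+\theta\Z\) is a ring, and~\(\theta\) is a unit in it
  with inverse \(1+\theta\).  Using~\ref{it:rotation}, identify both
  \(\K\)-groups of~\(A_\theta\) with this ring.  Let \(e\in A_\theta\)
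  be a projection of trace~\(\theta\).  The inclusion
  \(eA_\theta e\subseteq A_\theta\) is an isomorphism on ordered
  \(\K\)-theory.  So~\ref{it:Elliott} provides an isomorphism
  \(\rho\colon A_\theta\to eA_\theta e\) which, as an endomorphism
  of~\(A_\theta\), multiplies by~\(\theta\) on both \(\K_0\)
  and~\(\K_1\).

  Let \(\bar A\defeq\varinjlim(A_\theta,\rho)\) and let~\(\alpha\) be
  the automorphism of~\(\bar A\) that extends~\(\rho\).  The first
  copy of~\(A_\theta\) is a full corner in~\(\bar A\), so
  \(\bar A\sim A_\theta\).  Its unit cuts out
  \(A_\theta\rtimes_\rho\N\) as a full corner in
  \(\bar A\rtimes_\alpha\Z\).  So \(\bar A\rtimes_\alpha\Z\) is simple
  and purely infinite by~\ref{it:corner}.  It is nuclear and satisfies
  the UCT because both properties pass to crossed products
  by~\(\Z\), see~\cite{RS}.  On \(\K_*(\bar A)\), the map
  \(\Id-\alpha_*\) multiplies by the unit \(1-\theta=\theta^2\).
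  Hence \(\K_*(\bar A\rtimes_\alpha\Z)=0\) by the Pimsner--Voiculescu
  sequence~\cite{PV}.  Now~\ref{it:KP} gives
  \(\bar A\rtimes_\alpha\Z\sim\Otwo\).
\end{proof}

\section{Infinite tensor powers without a unit}
\label{sec:tensor}

If~\(D\) is unital, then \(D^{\otimes\Z}\) absorbs~\(D\) and carries a
shift automorphism.  We may also form an infinite tensor power with
respect to a projection in~\(D\).  The shift on such an algebra
underlies Cuntz's description of \(\Otwo\otimes\Comp\) as a crossed
product~\cite{Cuntz}.  Our algebras need not contain any non-zero
projection.  So we use a positive element instead, and we add a
half-open interval at each end of a finite tensor power to make the
connecting maps multiplicative.  The resulting inductive systems of
cones resemble the one in~\cite{Rordam:AH}.

\subsection{Height elements}

\begin{definition}
  \label{def:height}
  A \emph{height element} in~\(D\) is a positive element~\(h\) of
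  norm~\(1\) such that, for each irreducible representation~\(\pi\)
  of~\(D\), the operator~\(\pi(h)\) is non-zero and has spectrum
  \([0,\norm{\pi(h)}]\).  We then put
  \[
    \varepsilon(\pi)\defeq-\log\norm{\pi(h)}\in[0,\infty).
  \]
  We call~\(h\) \emph{peaked} if \(\norm{h+J}<1\) in~\(D/J\) for each
  non-zero ideal \(J\subseteq D\).
\end{definition}

\begin{lemma}
  \label{lem:height}
  Let~\(A\) be a non-zero nuclear \cstar{}algebra.  Then
  \(A\otimes\Otwo\) has a height element.  If~\(A\) is prime, then
  \(A\otimes\Otwo\) has a peaked height element.
\end{lemma}

\begin{proof}
  Let \(\kappa\in\Otwo\) be a positive element with spectrum
  \([0,1]\).  Let \(h_0\in A\) be a positive element of norm~\(1\)
  that no irreducible representation annihilates, for instance, a
  strictly positive one.  By Theorem~\ref{the:Prim}, an irreducible
  representation of \(A\otimes\Otwo\) has the same kernel as
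  \(\pi_0\otimes\iota\) for irreducible representations \(\pi_0\)
  of~\(A\) and \(\iota\) of~\(\Otwo\).  The spectrum of
  \(\pi_0(h_0)\otimes\iota(\kappa)\) consists of all products of
  points in the two spectra.  So it is \([0,\norm{\pi_0(h_0)}]\).
  Thus \(h\defeq h_0\otimes\kappa\) is a height element.

  Now let~\(A\) be prime.  The ideals in \(A\otimes\Otwo\) have the
  form \(J\otimes\Otwo\), and
  \(\norm{h+J\otimes\Otwo}\le\norm{h_0+J}\).  So it suffices to
  choose~\(h_0\) as above with \(\norm{h_0+J}<1\) for all non-zero
  ideals \(J\subseteq A\).

  Being separable and prime, \(A\) has a faithful irreducible
  representation~\(\pi\).  Fix a unit vector~\(\xi\) in its Hilbert
  space.  Since \(\Prim A\) is second countable, there are non-zero
  ideals \(J_1,J_2,\dotsc\) such that each non-zero ideal contains one
  of them.  The restriction of~\(\pi\) to~\(J_n\) is irreducible.  So
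  Kadison's Transitivity Theorem and functional calculus give positive
  contractions \(e_n\in J_n\) with \(\pi(e_n)\xi=\xi\) for \(n\ge1\).
  Let \(b\in A\) be a strictly positive contraction and put
  \[
    e_0\defeq e_1+(1-e_1)^{1/2}b(1-e_1)^{1/2},\qquad
    h_0\defeq\sum_{n=0}^\infty2^{-n-1}e_n.
  \]
  Then \(0\le e_1\le e_0\le1\) and \(\pi(e_0)\xi=\xi\).
  Hence~\(h_0\) is positive of norm~\(1\).  A representation that
  annihilates~\(h_0\) also annihilates \(e_0\) and~\(e_1\), hence
  also~\(b\), and so it is zero.  Finally,
  \(\norm{h_0+J_n}\le1-2^{-n-1}\) for \(n\ge1\).
\end{proof}

\subsection{The construction}

Fix a nuclear \cstar{}algebra~\(D\), a height element \(h\in D\), and
\(r\in\{\frac12,2\}\).  Let \(E\defeq\Cont_0((0,1])\) and let
\(t\in E\) be the identity function.  We extend functions in~\(E\)
by~\(0\) to~\([0,1]\).  Functional calculus defines
\(^*\)-homomorphisms
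\begin{alignat*}{2}
  \mu_-&\colon E\to E\otimes D,&\qquad
  f&\mapsto f(t^{1/2}\otimes h),\\
  \mu_+&\colon E\to D\otimes E,&\qquad
  g&\mapsto g(h\otimes t^r).
\end{alignat*}
They are injective because \(t^{1/2}\otimes h\) and \(h\otimes t^r\)
have spectrum~\([0,1]\).

For integers \(p\le q\), let \([p,q]\defeq\{p,\dotsc,q\}\) and
\[
  B_{[p,q]}\defeq E\otimes D^{\otimes[p,q]}\otimes E.
\]
Applying~\(\mu_-\) to the first factor embeds \(B_{[p,q]}\) into
\(B_{[p-1,q]}\).  Applying~\(\mu_+\) to the last factor embeds
\(B_{[p,q]}\) into \(B_{[p,q+1]}\).  These two operations commute.  So
we get an inductive system, indexed by the finite intervals in~\(\Z\).

\begin{definition}
  \label{def:B}
  Let \(B(D,h,r)\) be the inductive limit of this system.  We view
  each \(B_{[p,q]}\) as a subalgebra of it.  The \emph{shift} is the
  automorphism~\(\sigma\) of \(B(D,h,r)\) induced by the isomorphisms
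  \(B_{[p,q]}\to B_{[p+1,q+1]}\) that relabel the tensor factors.
\end{definition}

The shift is well defined because the formulas for~\(\mu_\pm\) do not
involve \(p\) and~\(q\).  The algebra \(B(D,h,r)\) is non-zero,
separable and nuclear.

Let \([p,q]\subseteq[p',q']\).  Iterating~\(\mu_\pm\), we see that the
embedding \(B_{[p,q]}\to B_{[p',q']}\) is given by
\begin{equation}
  \label{eq:embedding}
  f\otimes a\otimes g\mapsto f(x)\otimes a\otimes g(y)
\end{equation}
for \(f,g\in E\) and \(a\in D^{\otimes[p,q]}\), where
\begin{equation}
  \label{eq:xy}
  x\defeq t^{2^{p'-p}}\otimes\bigotimes_{n=p'}^{p-1}h^{2^{n+1-p}},
  \qquad
  y\defeq\Bigl(\bigotimes_{n=q+1}^{q'}h^{r^{n-q-1}}\Bigr)
  \otimes t^{r^{q'-q}}.
\end{equation}
So the exponents of~\(h\) tend to~\(0\) on the far left.  On the far
right, they tend to~\(0\) for \(r=\frac12\) and to~\(\infty\) for
\(r=2\).

\begin{lemma}
  \label{lem:absorb}
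  We have \(D\otimes B(D,h,r)\cong B(D,h,r)\).  If
  \(D=A\otimes\Otwo\), then \(B(D,h,r)\) also absorbs \(A\)
  and~\(\Otwo\) tensorially.
\end{lemma}

\begin{proof}
  Write \(B\defeq B(D,h,r)\).  For \(p\le0<q\), identify
  \(D\otimes B_{[p,q]}\) with \(B_{[p,q+1]}\) by inserting the extra
  factor~\(D\) between the positions \(0\) and~\(1\).  These
  isomorphisms intertwine the connecting maps, which only affect the
  two outer factors.  So they induce \(D\otimes B\cong B\).

  If \(D=A\otimes\Otwo\), then \(\Otwo\otimes D\cong D\) by
  Theorem~\ref{the:absorption}.  Hence \(\Otwo\otimes B\cong B\), and
  then \(A\otimes B\cong A\otimes\Otwo\otimes B\cong B\).
\end{proof}

\section{The action of the shift on ideals}
\label{sec:ideals}

We keep \(D\), \(h\) and~\(r\) as above and write
\(B\defeq B(D,h,r)\).  We will only need representations of the
building blocks \(B_{[p,q]}\), not of~\(B\) itself.

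\subsection{Detecting ideals}

A \emph{point} of \(B_{[p',q']}\) is an irreducible representation of
the form
\[
  \omega=\ev_{\exp(-u)}\otimes\pi_{p'}\otimes\dotsb\otimes\pi_{q'}
  \otimes\ev_{\exp(-v)},
\]
where \(u,v\in[0,\infty)\) and the~\(\pi_n\) are irreducible
representations of~\(D\).  By Theorem~\ref{the:Prim}, each primitive
ideal in \(B_{[p',q']}\) is the kernel of a point.  For
\(p,q\in[p',q']\), let
\begin{align*}
  L_p(\omega)&\defeq
  2^{p'-p}u+\sum_{n=p'}^{p-1}2^{n+1-p}\varepsilon(\pi_n),\\
  R_q(\omega)&\defeq
  r^{q'-q}v+\sum_{n=q+1}^{q'}r^{n-q-1}\varepsilon(\pi_n).
\end{align*}
The corresponding tensor factors of~\(\omega\) map the elements \(x\)
and~\(y\) in~\eqref{eq:xy} to positive operators of norm
\(\exp(-L_p(\omega))\) and \(\exp(-R_q(\omega))\).  If \(p'<p\) and
\(q<q'\), then both \(x\) and~\(y\) contain a power of~\(h\) as a
tensor factor.  Since~\(h\) is a height element, the spectra of these
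two operators are then the whole intervals
\begin{equation}
  \label{eq:spectra}
  \bigl[0,\exp(-L_p(\omega))\bigr]
  \qquad\text{and}\qquad
  \bigl[0,\exp(-R_q(\omega))\bigr].
\end{equation}

\begin{lemma}
  \label{lem:detect}
  Let \(J\subseteq B\) be a non-zero ideal.  There are integers
  \(p\le q\), non-zero ideals \(J_p,\dotsc,J_q\subseteq D\), and
  \(\delta>0\) with the following property.  Let \(m\in\Z\), let
  \(p'<p+m\) and \(q+m<q'\), and let~\(\omega\) be a point of
  \(B_{[p',q']}\) such that
  \begin{enumerate}
  \item\label{it:middle} \(\pi_{n+m}(J_n)\neq0\) for all
    \(n\in[p,q]\);
  \item\label{it:left} \(L_{p+m}(\omega)<\delta\);
  \item\label{it:right} \(R_{q+m}(\omega)<\delta\).
  \end{enumerate}
  Then~\(\omega\) does not vanish on \(\sigma^m(J)\cap B_{[p',q']}\).
\end{lemma}

\begin{proof}
  The ideal~\(J\) has non-zero intersection with some \(B_{[p,q]}\).
  By Theorem~\ref{the:Prim}, there are non-zero ideals
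  \(J_n\subseteq D\) and non-zero functions \(f,g\in E\) such that
  \(f\otimes a_p\otimes\dotsb\otimes a_q\otimes g\in J\) whenever
  \(a_n\in J_n\).  Choose \(\delta>0\) so small that neither \(f\)
  nor~\(g\) vanishes identically on \([0,\exp(-\delta)]\).

  Given \(m\) and~\(\omega\), use~\ref{it:middle} to choose
  \(a_n\in J_n\) with \(\pi_{n+m}(a_n)\neq0\).  The tensor above,
  viewed in \(B_{[p+m,q+m]}\), belongs to~\(\sigma^m(J)\).
  By~\eqref{eq:embedding}, \(\omega\) maps it to
  \[
    f(X)\otimes\pi_{p+m}(a_p)\otimes\dotsb\otimes\pi_{q+m}(a_q)
    \otimes g(Y)
  \]
  for certain positive operators \(X\) and~\(Y\).  Their spectra
  contain \([0,\exp(-\delta)]\) by \eqref{eq:spectra}, \ref{it:left}
  and~\ref{it:right}.  So all the tensor factors are non-zero.
\end{proof}

\subsection{The mixing case}

\begin{proposition}
  \label{pro:mixing}
  The shift on \(B(D,h,\frac12)\) is mixing.
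\end{proposition}

\begin{proof}
  Let \(I\) and~\(J\) be non-zero ideals.  Lemma~\ref{lem:detect}
  gives an interval \([p,q]\) and ideals \(I_p,\dotsc,I_q\) for~\(I\),
  and an interval \([k,l]\) and ideals \(J_k,\dotsc,J_l\) for~\(J\).
  We may use the same~\(\delta\) for both.  Choose irreducible
  representations \(\varphi_n\) and~\(\psi_n\) of~\(D\) with
  \(\varphi_n(I_n)\neq0\) for \(n\in[p,q]\) and \(\psi_n(J_n)\neq0\)
  for \(n\in[k,l]\).  Since \(\norm h=1\), there is also an
  irreducible representation~\(\pi_*\) with \(\varepsilon(\pi_*)=0\).

  Let \(m>q-k\) and \(F\defeq[p-1,l+m+1]\).  Define a point~\(\omega\)
  of~\(B_F\) by \(u=v=0\) and
  \[
    \pi_n\defeq
    \begin{cases}
      \varphi_n&\text{if }n\in[p,q],\\
      \psi_{n-m}&\text{if }n\in[k+m,l+m],\\
      \pi_*&\text{otherwise.}
    \end{cases}
  \]
  Then \(L_p(\omega)=0\), \(R_{l+m}(\omega)=0\), and
  \[
    R_q(\omega)=2^{-m}\sum_{n=k}^l2^{q+1-n}\varepsilon(\psi_n),
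    \qquad
    L_{k+m}(\omega)=2^{-m}\sum_{n=p}^q2^{n+1-k}\varepsilon(\varphi_n).
  \]
  Both numbers are less than~\(\delta\) for all sufficiently
  large~\(m\).  By Lemma~\ref{lem:detect}, \(\omega\) then vanishes
  neither on \(I\cap B_F\) nor on \(\sigma^m(J)\cap B_F\).
  Since~\(\omega\) is irreducible, its kernel is a prime ideal.  Hence
  \(I\cap\sigma^m(J)\cap B_F\neq0\).
\end{proof}

\subsection{The spreading case}

Now let \(r=2\).  The growing exponents on the right will force
\(\norm{\pi_n(h)}\) to be close to~\(1\) for large~\(n\).  If~\(h\) is
peaked, then such a representation~\(\pi_n\) cannot annihilate a given
non-zero ideal.

\begin{proposition}
  \label{pro:spreading}
  If~\(h\) is peaked, then the shift on \(B(D,h,2)\) is spreading.
\end{proposition}

\begin{proof}
  Let~\(J\) be a non-zero ideal and~\(\ideal\) a primitive ideal
  in~\(B\).  Let \(p\), \(q\), \(J_p,\dotsc,J_q\) and~\(\delta\) be as
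  in Lemma~\ref{lem:detect}.  Choose \(k\le l\) with
  \(B_{[k,l]}\not\subseteq\ideal\), and let
  \[
    w\defeq t\otimes h\otimes\dotsb\otimes h\otimes t\in B_{[k,l]}.
  \]
  No point of \(B_{[k,l]}\) annihilates~\(w\).  So~\(w\) generates
  \(B_{[k,l]}\) as an ideal, and \(w\notin\ideal\).  Write
  \(\norm{w+\ideal}=\exp(-M)\) with \(M\in[0,\infty)\).

  Let \(m>l-p\), \(q'\defeq q+m+1\) and \(F\defeq[k,q']\).  The
  quotient \(B_F/(\ideal\cap B_F)\) embeds into \(B/\ideal\), and the
  norm of an element of a \cstar{}algebra is attained in some
  irreducible representation.  So there is a point~\(\omega\)
  of~\(B_F\) that vanishes on \(\ideal\cap B_F\) and satisfies
  \(\norm{\omega(w)}=\exp(-M)\).  By \eqref{eq:embedding}
  and~\eqref{eq:xy}, this equation says that
  \[
    u+\sum_{n=k}^l\varepsilon(\pi_n)
    +\sum_{n=l+1}^{q'}2^{n-l-1}\varepsilon(\pi_n)+2^{q'-l}v=M.
  \]
  All summands are non-negative.  With the constant
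  \(c\defeq2^{l+1}M\), which does not depend on~\(m\), we get
  \begin{equation}
    \label{eq:decay}
    u\le M,\qquad
    \varepsilon(\pi_n)\le2^{-n}c\quad\text{for all }n\in F,\qquad
    2v\le2^{-q'}c.
  \end{equation}

  We claim that~\(\omega\) satisfies the three conditions in
  Lemma~\ref{lem:detect} for all sufficiently large~\(m\).  For
  \(n\in[p,q]\), the estimate~\eqref{eq:decay} gives
  \[
    \norm{\pi_{n+m}(h)}\ge\exp(-2^{-n-m}c).
  \]
  The right hand side tends to~\(1\) for \(m\to\infty\).  So it
  eventually exceeds \(\norm{h+J_n}\) because~\(h\) is peaked.  Then
  \(\pi_{n+m}\) cannot factor through \(D/J_n\).  This is
  condition~\ref{it:middle}.  The estimate~\eqref{eq:decay} also gives
  \begin{align*}
    L_{p+m}(\omega)
    &=2^{k-p-m}u+\sum_{n=k}^{p+m-1}2^{n+1-p-m}\varepsilon(\pi_n)\\
    &\le2^{k-p-m}M+(p+m-k)\,2^{1-p-m}c,\\
    R_{q+m}(\omega)&=2v+\varepsilon(\pi_{q'})\le2^{-q-m}c.
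  \end{align*}
  Both bounds tend to~\(0\) for \(m\to\infty\).  This proves the
  claim.

  Thus, for all sufficiently large~\(m\), there is a point of~\(B_F\)
  that vanishes on \(\ideal\cap B_F\) but not on
  \(\sigma^m(J)\cap B_F\).  Hence \(\sigma^m(J)\not\subseteq\ideal\).
\end{proof}

\section{The structure theorem}
\label{sec:main}

\begin{theorem}[Nuclear algebras as iterated crossed products]
  \label{the:main}
  Let
  \[
    (G_1,\dotsc,G_{10})\defeq(\Z,\Z,\Z,\T,\T,\Z,\Z,\T,\T,\T).
  \]
  Let~\(A\) be a non-zero separable nuclear \cstar{}algebra, for
  instance, \(A=\C\).  A separable \cstar{}algebra~\(A'\) is non-zero
  and nuclear if and only if there are continuous actions
  \(\alpha_1,\dotsc,\alpha_{10}\) with
  \[
    A'\otimes\Comp\cong
    \bigl(\dotsb\bigl(((A\otimes\Comp)\rtimes_{\alpha_1}G_1)
    \rtimes_{\alpha_2}G_2\bigr)\dotsb\bigr)\rtimes_{\alpha_{10}}G_{10}.
  \]
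\end{theorem}

The proof will pass through an algebra~\(Y\) that absorbs both \(A\)
and~\(A'\) and from which two crossed products by~\(\Z\) lead
to~\(\Otwo\).  The next two propositions provide one tensor factor
of~\(Y\) each.

\begin{proposition}
  \label{pro:to_prime}
  Let \(A\) and~\(A'\) be non-zero and nuclear.  There are nuclear
  \cstar{}algebras \(B_1\) and~\(P\) such that~\(P\) is prime,
  \(B_1\step{\Z}P\), and
  \[
    A\otimes B_1\cong A'\otimes B_1\cong\Otwo\otimes B_1\cong B_1.
  \]
\end{proposition}

\begin{proof}
  Choose height elements \(h\in A\otimes\Otwo\) and
  \(h'\in A'\otimes\Otwo\) by Lemma~\ref{lem:height}.  Let
  \[
    B_1\defeq B(A\otimes\Otwo,h,\tfrac12)\otimes
    B(A'\otimes\Otwo,h',\tfrac12)\otimes\Cont(\T).
  \]
  This algebra absorbs \(A\), \(A'\) and~\(\Otwo\) by
  Lemma~\ref{lem:absorb}.  The shifts on the first two factors are
  mixing by Proposition~\ref{pro:mixing}, and hence so is their tensor
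  product.  Lemma~\ref{lem:rotation} gives an automorphism of~\(B_1\)
  with a prime crossed product~\(P\).  It is nuclear because~\(B_1\)
  is.
\end{proof}

\begin{proposition}
  \label{pro:to_O2}
  Let~\(P\) be prime and nuclear.  There is a nuclear
  \cstar{}algebra~\(B_2\) with \(B_2\step{\Z}\Otwo\) and
  \(P\otimes B_2\cong\Otwo\otimes B_2\cong B_2\).
\end{proposition}

\begin{proof}
  Choose a peaked height element \(h\in P\otimes\Otwo\) by
  Lemma~\ref{lem:height}.  Let
  \[
    B_2\defeq B(P\otimes\Otwo,h,2)\otimes\Cont(\T).
  \]
  This algebra absorbs \(P\) and~\(\Otwo\) by Lemma~\ref{lem:absorb}.
  Proposition~\ref{pro:spreading} and Lemma~\ref{lem:rotation} give
  \(B_2\step{\Z}S\) for a simple nuclear \cstar{}algebra~\(S\).  Now
  Lemma~\ref{lem:steps}\ref{it:tensor} and
  Corollary~\ref{cor:absorption} yield
  \[
    B_2\cong B_2\otimes\Otwo\step{\Z}S\otimes\Otwo\sim\Otwo.\qedhere
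  \]
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{the:main}}]
  An iterated crossed product as in the statement is non-zero and
  nuclear by Lemma~\ref{lem:steps}\ref{it:nuclear}.

  Conversely, let~\(A'\) be non-zero and nuclear.  Choose \(B_1\)
  and~\(P\) by Proposition~\ref{pro:to_prime}.  Choose~\(B_2\) for
  this~\(P\) by Proposition~\ref{pro:to_O2}.  Let
  \(Y\defeq B_1\otimes B_2\).  Then
  \[
    Y\step{\Z}P\otimes B_2\cong B_2\step{\Z}\Otwo.
  \]
  Let~\(C\) be either \(A\) or~\(A'\).  We tensor this chain and the
  one in Proposition~\ref{pro:O2} with~\(C\).  Since
  \(C\otimes Y\cong Y\), we get
  \begin{gather}
    \label{eq:chain_Y}
    Y\step{\Z}C\otimes B_2\step{\Z}C\otimes\Otwo,\\
    \label{eq:chain_O2}
    C\step{\Z}C\otimes\Cont(\T)\step{\Z}C\otimes A_\theta
    \step{\Z}C\otimes\Otwo.
  \end{gather}
  By Lemma~\ref{lem:steps}\ref{it:dual}, we may traverse each step
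  backwards if we replace \(\Z\) by~\(\T\).  We
  follow~\eqref{eq:chain_O2} forwards and~\eqref{eq:chain_Y} backwards
  for \(C=A\).  Then we follow~\eqref{eq:chain_Y} forwards
  and~\eqref{eq:chain_O2} backwards for \(C=A'\).  This gives
  \begin{multline}
    \label{eq:chain}
    A\step{\Z}A\otimes\Cont(\T)\step{\Z}A\otimes A_\theta
    \step{\Z}A\otimes\Otwo\step{\T}A\otimes B_2\step{\T}Y\\
    \step{\Z}A'\otimes B_2\step{\Z}A'\otimes\Otwo
    \step{\T}A'\otimes A_\theta\step{\T}A'\otimes\Cont(\T)\step{\T}A'.
  \end{multline}
  By Lemma~\ref{lem:steps}\ref{it:stable}, the stabilisation of each
  algebra in this chain is isomorphic to a crossed product of the
  stabilisation of the previous one.
\end{proof}

\section{Special cases and applications}
\label{sec:applications}

\subsection{Simple and prime algebras}

The chain starting at~\(\C\) may be shortened under assumptions on the
ideals of~\(A'\).  If~\(A'\) is simple, then
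\(A'\otimes\Otwo\sim\Otwo\).  So we may omit the four middle steps
in~\eqref{eq:chain}:
\[
  A'\otimes\Comp\cong
  \Comp\rtimes\Z\rtimes\Z\rtimes\Z\rtimes\T\rtimes\T\rtimes\T.
\]
This case uses only Lemma~\ref{lem:steps} and
Section~\ref{sec:Cuntz}.  If~\(A'\) is prime, then
Proposition~\ref{pro:to_O2} for \(P=A'\) gives
\(\Otwo\step{\T}B_2\cong A'\otimes B_2\step{\Z}A'\otimes\Otwo\).  So
eight steps suffice.

\subsection{The choice of groups}

Neither group can be dropped from~\eqref{eq:intro}.  If we use
only~\(\Z\), then the Pimsner--Voiculescu sequence shows that the
\(\K\)-theory remains finitely generated.  If we use only~\(\T\), then
we never leave the class of direct sums of elementary
\cstar{}algebras.  Indeed, an action of~\(\T\) on such a sum fixes each
summand and is implemented there by a unitary representation.  We may,
however, use the same group in each step.

\begin{corollary}
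  \label{cor:one_group}
  Any non-zero separable nuclear \cstar{}algebra is stably isomorphic
  to a tenfold iterated crossed product of~\(\Comp\) by the group
  \(\Z\times\T\).
\end{corollary}

\begin{proof}
  Let \(C_0=C_{10}\defeq\C\) and \(C_i\defeq\Cont_0(\Z)\) for
  \(1\le i\le9\).  Trivial actions give \(\C\step{\T}\Cont_0(\Z)\) and
  \(\Cont_0(\Z)\step{\T}\Cont_0(\Z^2)\cong\Cont_0(\Z)\).  Their duals
  give \(\Cont_0(\Z)\step{\Z}\C\) and
  \(\Cont_0(\Z)\step{\Z}\Cont_0(\Z)\).  Since \(\hat G_1=\T\) and
  \(\hat G_{10}=\Z\), we get \(C_{i-1}\step{\hat G_i}C_i\) for
  \(i=1,\dotsc,10\).  Tensor this chain with~\eqref{eq:chain} for
  \(A=\C\), using Lemma~\ref{lem:steps}\ref{it:tensor}.
\end{proof}

\subsection{Permanence properties and the UCT}

Theorem~\ref{the:main} gives an induction principle for nuclear
\cstar{}algebras.

\begin{corollary}
  \label{cor:permanence}
  Let~\(\mathcal C\) be a class of separable \cstar{}algebras that is
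  closed under stable isomorphism and under crossed products by \(\Z\)
  and~\(\T\).  Let~\(D\) be any separable \cstar{}algebra and let
  \(A\) be non-zero, separable and nuclear.  Then \(D\in\mathcal C\)
  if and only if \(D\otimes A\in\mathcal C\).  In particular,
  if~\(\mathcal C\) contains one non-zero nuclear \cstar{}algebra,
  then it contains all non-zero separable nuclear \cstar{}algebras.
\end{corollary}

\begin{proof}
  Tensor the chains from~\(\C\) to~\(A\) and from~\(A\) to~\(\C\)
  with~\(D\).  The last claim is the case \(D=\C\).
\end{proof}

So if we add crossed products by~\(\T\) to the operations that define
the bootstrap class in~\cite{RS}, then we get all separable nuclear
\cstar{}algebras.  Extensions, inductive limits and crossed products
by~\(\R\) then become redundant.

\begin{remark}
  Take \(A=\C\) in~\eqref{eq:chain}.  The algebras reached after the
  first seven steps always satisfy the UCT: the first two are
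  \(\Cont(\T)\) and~\(A_\theta\), and the other five absorb~\(\Otwo\)
  and so are \(\KK\)-equivalent to~\(0\).  The last three algebras are
  \(\KK\)-equivalent to finite direct sums of copies of~\(A'\) and its
  suspension.  They satisfy the UCT if and only if~\(A'\) does.  Thus
  the UCT can only be lost in the eighth step.  This agrees with
  Kirchberg's reduction of the UCT problem to circle actions.
\end{remark}

\subsection{Groupoid fibrations}

Let \(L\to H\) be a fibration of second countable, locally compact,
Hausdorff groupoids with fibre~\(G\), and assume that \(G\) and~\(H\)
have Haar systems.  By \cite[Theorem~6.2]{BM}, \(\Cst(L)\) is the
section algebra of a saturated Fell bundle over~\(H\) with unit
fibre~\(\Cst(G)\).  Call an action \emph{geometric} if it is Morita
equivalent to a Fell bundle of this kind.  The crossed product for a
geometric action is then stably isomorphic to a groupoid
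\cstar{}algebra.  The first two actions in~\eqref{eq:intro} are
geometric.

There are separable continuous-trace \cstar{}algebras that are not
stably isomorphic to any groupoid \cstar{}algebra~\cite{BS}.  So
Theorem~\ref{the:main} would be false for geometric actions, however
many steps and whichever groupoids we allowed.  Any description of all
nuclear \cstar{}algebras as iterated crossed products has to use
actions that do not come from groupoid fibrations.

\end{document}
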